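\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{The Optimal Decay of the Potential in Dispersive Estimates for Discrete Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let \(H=H_0+V\), where \(H_0\) is the discrete Laplacian on \(\Z^d\),
\(d\geq3\), and \(V\) is real and creates no eigenvalue or resonance in
\([0,4d]\). We determine how fast \(V\) must decay for the continuous part
of \(e^{-itH}\) to keep the free \(\ell^1\)-to-\(\ell^\infty\) rate
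\(|t|^{-d/3}\). This rate holds for all such \(V\in\ell^s(\Z^d)\) if and
only if
\[
s<\frac{2d}{d+1},
\]
and for all such \(V=O(|x|^{-\beta})\) if and only if \(\beta>(d+1)/2\).
At the endpoint it fails for arbitrarily small potentials. Beyond the
endpoint a slower rate takes over: for \(d\geq4\) and
\((d+5)/4\leq\beta\leq(d+1)/2\), the optimal decay exponent is
\[
\frac{d-1+2\beta}{6}.
\]
The upper bounds rest on separation of variables in cosine coordinates.
The lower bounds come from potentials that focus a slowly dispersing wave
packet onto one lattice site.
\end{abstract}

\maketitle

\section{Introduction}

Dispersive estimates are a principal tool in the long-time analysis of
Schr\"odinger equations, and a basic question is which potentials preserve
them. On \(\R^d\), the theory begins with Journ\'e, Soffer, and Sogge
\cite{JSS}. Goldberg \cite{Goldberg} reached almost critical Lebesgue
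classes in dimension three, and Goldberg and Visan \cite{GV} showed that
decay alone is insufficient in higher dimensions. For the discrete
Laplacian \(H_0\) on \(\Z^d\), Stefanov and Kevrekidis \cite{SK} proved the
sharp bound
\begin{equation}\label{eq:free}
\|e^{-itH_0}\|_{\ell^1\to\ell^\infty}\leq C\jb t^{-d/3},
\qquad \jb t=(1+|t|^2)^{1/2}.
\end{equation}

For \(d=1\), this bound was extended to \(H_0+V\) under successively weaker
decay conditions in \cite{PS,CT,EKT}. These proofs use Jost solutions, which
have no counterpart in higher dimensions. For \(d\geq2\) the literature
concerns decay in weighted \(\ell^2\) spaces; see Komech, Kopylova, and
Vainberg \cite{KKV} for \(d=2\) and Kopylova \cite{Kopylova} for \(d=3\).
The recent work of Chen, Huang, and Yao \cite{CHY} treats all threshold
types on \(\Z^3\) when \(|V(x)|\leq C\jb x^{-\beta}\) with \(\beta>11\).
For strongly localized potentials, unweighted bounds can be soft. For
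instance, if \(d\geq4\) and \(V\) is small in \(\ell^1\), one simply
iterates Duhamel's formula. The problem considered here is to find where
the free rate stops being valid, and what replaces it.

We show that the transition occurs at \(\ell^{2d/(d+1)}\), or at
\(\beta=(d+1)/2\), in every dimension \(d\geq3\), and we compute the decay
exponent on an interval beyond the transition. In dimension three the
critical space is \(\ell^{3/2}\).

Our method comes from Y.~Chen's work on uniform resolvent estimates
\cite{Chen}. There the Fermi surface is written as a hyperplane in the
variables \(c_j=\cos\xi_j\), and the constraint is replaced by an integral
over a dual variable. H\"older's inequality is then applied to the
resulting product of one-dimensional oscillatory integrals. You and Zhan
\cite{YZ} used such a factorization for the free lattice wave equation;
see also Cheng \cite{Cheng} for a fourth-order equation. Supremum bounds
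of this kind do not reach the critical class of potentials. We use the
factorization to prove two averaged estimates instead, one in the energy
and one in space. The second is related to the \(L^4\) bounds of Erd\H os
and Salmhofer \cite{ES} for Fermi surfaces in dimension three.

\subsection*{Main results}
Let \(d\geq3\). The operator \(H_0\) is the Fourier multiplier on \(\Z^d\)
with symbol
\[
h_0(\xi)=2d-2\sum_{j=1}^d\cos\xi_j,\qquad \xi\in(\R/2\pi\Z)^d.
\]
Put \(R_0(z)=(H_0-z)^{-1}\), and let \(R_0^+(\lambda)\) be given by the
pointwise limit of the kernels as \(z\to\lambda+i0\). All potentials are
real and tend to zero at infinity. We write \(H=H_0+V\), and \(P_c\) for
the projection onto the continuous subspace of \(H\).

We use two known bounds, due to Taira \cite{Taira} and to Tadano and Taira
\cite{TT}, respectively:
\begin{align}
\sup_{z\notin\R}\|R_0(z)\|_{\ell^{6/5}\to\ell^6}&<\infty,\qquad d=3,
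\label{eq:taira}\\
\sup_{z\notin\R}\|\jb x^{-1}R_0(z)\jb x^{-1}\|_{\ell^2\to\ell^2}&<\infty,
\qquad d\geq3.\label{eq:tt}
\end{align}
Set \(V^{1/2}=\operatorname{sgn}(V)|V|^{1/2}\). By these bounds and
\cite[Proposition~2.1]{Chen}, the operator
\(|V|^{1/2}R_0^+(\lambda)V^{1/2}\) is bounded on \(\ell^2\), with norm at
most a constant times
\(\min\{\|V\|_{2d/(d+1)},\|\jb x^2V\|_\infty\}\). We call \(V\)
\emph{nonresonant} if
\[
1+|V|^{1/2}R_0^+(\lambda)V^{1/2}
\quad\text{is injective on \(\ell^2\) for every }\lambda\in[0,4d].
\]
This is the usual exclusion of eigenvalues and resonances. It holds for
small potentials. For finitely supported potentials, eigenvalues and
resonances in \((0,4d)\) do not occur \cite{IM,NT}.

\begin{theorem}[The free rate]\label{thm:free}
Let \(d\geq3\) and \(1\leq s<2d/(d+1)\). If \(V\in\ell^s(\Z^d)\) is
nonresonant, then
\[
\|e^{-itH}P_c\|_{\ell^1\to\ell^\infty}\leq C\jb t^{-d/3},\qquad t\in\R.
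\]
In particular, this holds for nonresonant \(V=O(\jb x^{-\beta})\) with
\(\beta>(d+1)/2\).
\end{theorem}

\begin{theorem}[Slowly decaying potentials]\label{thm:slow}
Let \(d\geq4\) and \(2<\beta\leq(d+1)/2\). If \(V=O(\jb x^{-\beta})\) is
nonresonant, then for every \(\varepsilon>0\),
\[
\|e^{-itH}P_c\|_{\ell^1\to\ell^\infty}
\leq C_\varepsilon\jb t^{-\alpha+\varepsilon},
\qquad
\alpha=\min\left\{\frac{d-1+2\beta}{6},\ \beta-1\right\}.
\]
The minimum equals \((d-1+2\beta)/6\) when \(\beta\geq(d+5)/4\).
\end{theorem}

\begin{theorem}[Necessary conditions]\label{thm:sharp}
Let \(d\geq3\), \(2\leq\beta\leq(d+1)/2\), and \(\varepsilon>0\). There is
a nonresonant \(V\) with \(|V(x)|\leq\varepsilon\jb x^{-\beta}\) such that
\(H\) has purely absolutely continuous spectrum and
\[
\limsup_{t\to\infty}\,t^{(d-1+2\beta)/6}
\|e^{-itH}\|_{\ell^1\to\ell^\infty}>0.
\]
If \(\beta=(d+1)/2\), one can also arrange that
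\(\|V\|_{2d/(d+1)}\leq\varepsilon\) and
\[
\limsup_{t\to\infty}\,t^{d/3}\|e^{-itH}\|_{\ell^1\to\ell^\infty}=\infty.
\]
Thus both ranges in Theorem~\ref{thm:free} are optimal, and the exponent
\(\alpha\) in Theorem~\ref{thm:slow} is optimal for \(\beta\geq(d+5)/4\).
\end{theorem}

\begin{remark}
For \(2<\beta<(d+5)/4\), our upper and lower bounds do not match, and the
optimal exponent is left open. We also do not decide whether the factor
\(\jb t^\varepsilon\) in Theorem~\ref{thm:slow} is needed when
\(\beta<(d+1)/2\).
\end{remark}

\subsection*{Proof strategy and organization}
We split the free resolvent into pieces \(R_T\) that propagate for a time
comparable to \(T\). A telescoping identity writes the perturbed Green
function as a sum of terms \((a^x,R_Ta^y)\), where \(a^x\) is a point mass
corrected by the potential. Each term is smooth in the energy at scale
\(1/T\), so its time decay is governed by its integral over the energy.

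H\"older's inequality for products of Bessel functions shows that the
kernel of \(R_T\) has size about \(T^{-d/3}\) after integration in the
energy. Theorem~\ref{thm:free} also requires \(a^x\in\ell^1\), for which we
need the Green function to lie in \(\ell^q\) for all \(q>2d/(d-1)\). In
cosine coordinates this becomes the integrability of a negative power of
the curvature. A positivity argument reduces all \(d\geq4\) and all
energies to one hyperplane in \(\R^4\), on which the curvature factors into
linear forms. For \(d=3\) we obtain integrability on average in the energy,
and we use norms that depend on the energy.

Applications are given in Section~\ref{sec:app}, and the telescoping
argument in Section~\ref{sec:red}. Section~\ref{sec:1d} contains the Bessel
function bounds. Theorem~\ref{thm:slow} is proved at the end of
Section~\ref{sec:sep}, and Theorem~\ref{thm:free} at the end of
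Section~\ref{sec:cos}. The counterexamples are built in
Section~\ref{sec:sharp}.

\section{Applications}\label{sec:app}

\subsection{Small solutions of the nonlinear equation}

\begin{proposition}
Let \(V\) be as in Theorem~\ref{thm:free}, and assume that \(H\) has no
eigenvalues. Let \(p>3\) if \(d=3\), and \(p\geq3\) if \(d\geq4\). If
\(\|u(0)\|_1\) is sufficiently small, the solution of
\(i\partial_tu=Hu\pm|u|^{p-1}u\) satisfies
\(\|u(t)\|_\infty\leq C\jb t^{-d/3}\|u(0)\|_1\).
\end{proposition}

\begin{proof}
The solution is global and its \(\ell^2\) norm is conserved. Put
\(a=\|u(0)\|_1\) and
\(M(t)=\sup_{|\tau|\leq t}\jb\tau^{d/3}\|u(\tau)\|_\infty\). We have
\(\||u|^p\|_1\leq a^2\|u\|_\infty^{p-2}\), and
\[
\int_0^t\jb{t-\tau}^{-d/3}\jb\tau^{-(p-2)d/3}\,d\tau\leq C\jb t^{-d/3}.
\]
Duhamel's formula and Theorem~\ref{thm:free} give
\(M\leq Ca+Ca^2M^{p-2}\). For small \(a\), continuity of \(M\) yields
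\(M\leq2Ca\).
\end{proof}

\subsection{The Green function and distorted plane waves}

\begin{proposition}
Let \(d\geq4\), let \(V\) be as in Theorem~\ref{thm:free}, and let
\(R^+(\lambda)=(H-\lambda-i0)^{-1}\). For \(q>2d/(d-1)\), the norm
\(\|R^+(\lambda)\delta_x\|_q\) is bounded uniformly in
\(\lambda\in[0,4d]\) and \(x\in\Z^d\). The distorted plane waves
\[
e^{ix\cdot\xi}-\sum_zR^+(h_0(\xi);x,z)V(z)e^{iz\cdot\xi}
\]
are bounded uniformly in \(x\) and \(\xi\).
\end{proposition}

\begin{proof}
Increase \(s\), keeping \(s<2d/(d+1)\), until its conjugate exponent \(s'\)
is finite and at most \(q\). The proof of Theorem~\ref{thm:free} shows that
Proposition~\ref{prop:tele} applies with \(X=\ell^{s'}\) and \(Y=\ell^1\).
Letting \(T\to\infty\) in \eqref{eq:Gbounds} gives the first claim. The
second follows from H\"older's inequality and the symmetry of the kernel.
\end{proof}

\section{Resolvent reductions}\label{sec:red}

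Throughout, \(T\geq1\) is a power of \(2\) and \(I_0=[-1,4d+1]\). We write
\(A\lesssim B\) for \(A\leq CB\), and \(A\lessapprox B\) if
\(A\leq C_\varepsilon T^\varepsilon B\) for every \(\varepsilon>0\). The
pairing \((f,g)=\sum_xf(x)g(x)\) is bilinear. Unlabelled operator norms are
taken on \(\ell^2\).

Fix \(\phi_0\in C_c^\infty((-2,2))\) equal to \(1\) on \([-1,1]\), and put
\(\phi(t)=\phi_0(t)-\phi_0(2t)\) for \(t>0\). Define
\[
S_T(\lambda)=i\int_0^\infty\phi_0(t/T)e^{-it(H_0-\lambda)}\,dt,
\qquad
R_T(\lambda)=i\int_0^\infty\phi(t/T)e^{-it(H_0-\lambda)}\,dt.
\]
Then \(R_T=S_T-S_{T/2}\). Every estimate for \(R_T\) below is understood,
and proved, for an arbitrary smooth \(\phi\) supported in \([1/2,2]\), with
only the implied constant depending on \(\phi\). It therefore holds for
\(T^{-n}\partial_\lambda^nR_T\) as well.

Let \(X,Y\) be Banach spaces of sequences with continuous point evaluations
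and continuous inclusions \(\ell^1\subset Y\subset\ell^2\subset X\). We call
\((X,Y)\) \emph{admissible} for \(V\) if \(|V|^{1/2}X\subset\ell^2\), the
truncations \(\one_{\{|x|\leq n\}}V\) converge to \(V\) in the norm of
\(\mathcal B(X,Y)\), and for some \(\varepsilon_0>0\),
\begin{equation}\label{eq:adm}
\sup_{\lambda\in\R}\|R_T(\lambda)\|_{Y\to X}\lesssim T^{-\varepsilon_0}.
\end{equation}
The next argument is modelled on Meyer's telescoping proof of
paralinearization \cite{Meyer}.

\begin{proposition}[Telescoping]\label{prop:tele}
Let \(V\) be nonresonant and \((X,Y)\) admissible. There are a compact
interval \(I\subset I_0\), containing \([0,4d]\) in its interior, and a
number \(T_0\) such that
\[
G_T(\lambda)=(1+S_T(\lambda)V)^{-1}S_T(\lambda)
\]
is defined for \(\lambda\in I\) and \(T\geq T_0\). It converges to
\(R^+(\lambda)\) in \(\mathcal B(Y,X)\), uniformly on \(I\). For
\(n\geq0\),
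\begin{equation}\label{eq:Gbounds}
\|\partial_\lambda^nG_T\|_{Y\to X}\lesssim T^n,
\qquad
\|\partial_\lambda^n(G_T-G_{T/2})\|_{Y\to X}\lesssim T^{n-\varepsilon_0},
\end{equation}
where \(T>T_0\) in the second bound.

Put \(a_T^x=\delta_x-VG_T\delta_x\), and let \(\chi\) be smooth, supported
in the interior of \(I\), and equal to \(1\) on \([0,4d]\). Suppose that
\(0<\alpha\leq d/3\) and
\begin{equation}\label{eq:goal}
\sup_{x,y}\left|\int e^{-it\lambda}\chi(\lambda)
\bigl(a_T^x,R_Ta_{T/2}^y\bigr)\,d\lambda\right|
\lesssim T^{-\alpha}(1+|t|/T)^{-d}
\end{equation}
for \(T>T_0\) and \(t\in\R\). Then
\(\|e^{-itH}P_c\|_{\ell^1\to\ell^\infty}\lesssim\jb t^{-\alpha}\).
\end{proposition}

\begin{proof}
For \(\operatorname{Im}z>0\), the operator \(R_T(z)\) is the Poisson
integral of its values on \(\R\), so it also satisfies \eqref{eq:adm}.
Hence \(S_T\) converges in \(\mathcal B(Y,X)\), uniformly on the closed
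upper half-plane, to a continuous extension of \(R_0\).

The operator \(R_0^+(\lambda)V\) is compact on \(X\). Suppose that
\(\lambda\in[0,4d]\) and \(u=-R_0^+(\lambda)Vu\) with \(u\in X\). Then
\(|V|^{1/2}u\in\ell^2\) is annihilated by
\(1+|V|^{1/2}R_0^+(\lambda)V^{1/2}\). Thus \(Vu=0\), and so \(u=0\). By the
Fredholm alternative, continuity, and compactness, we can choose \(I\) and
\(T_0\) so that \(1+S_TV\) and \(1+R_0^+V\) have uniformly bounded inverses
on \(X\). The resolvent identity shows that \((H-z)^{-1}\) has continuous
boundary values \(R^+=\lim G_T\) on \(I\).

Direct computation gives
\begin{equation}\label{eq:identities}
\begin{aligned}
G_T-G_{T/2}&=(1-G_TV)R_T(1-VG_{T/2}),\\
\partial_\lambda G_T&=(1-G_TV)(\partial_\lambda S_T)(1-VG_T).
\end{aligned}
\end{equation}
Since \(\|\partial_\lambda^nS_T\|_{Y\to X}\lesssim T^n\), the bounds
\eqref{eq:Gbounds} follow by induction and Leibniz' rule.

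The operator \(1+S_TV\) is also injective on \(\ell^2\), hence invertible
there. So \(G_T\) is a smooth family of bounded operators on \(\ell^2\).
Its kernel is symmetric, because those of \(S_T\) and \(V\) are. The first
identity in \eqref{eq:identities} now gives
\[
R^+(\lambda;x,y)=G_{T_0}(\lambda;x,y)
+\sum_{T>T_0}\bigl(a_T^x,R_Ta_{T/2}^y\bigr).
\]
The first term is smooth in \(\lambda\), uniformly in \(x,y\). Summing
\eqref{eq:goal} over dyadic \(T\), we see that the Fourier transform of
\(\chi R^+(\cdot;x,y)\) is \(O(\jb t^{-\alpha})\), uniformly in \(x,y\).

The spectrum of \(H\) in the interior of \(I\) is absolutely continuous,
and its essential spectrum is \([0,4d]\). Thus \(P_c=\chi(H)\), and Stone's
formula
\[
(e^{-itH}P_c)(x,y)=\frac1\pi\int e^{-it\lambda}\chi(\lambda)
\operatorname{Im}R^+(\lambda;x,y)\,d\lambda
\]
finishes the proof.
\end{proof}

\section{One-dimensional estimates}\label{sec:1d}

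The convolution kernel of \(e^{-itH_0}\) is
\(K(t,x)=e^{-2dit}\prod_ji^{x_j}J_{x_j}(2t)\), where \(J_n\) is the Bessel
function. The kernel of \(R_T\) therefore satisfies
\begin{equation}\label{eq:product}
|R_T(\lambda,x)|=\frac12\left|\int_T^{4T}e^{i(\lambda/2-d)\tau}
\phi\Bigl(\frac\tau{2T}\Bigr)\prod_{j=1}^dJ_{x_j}(\tau)\,d\tau\right|.
\end{equation}
This is the factorization of \cite{Chen}, with time as the variable dual to
the energy constraint. The following bounds are classical. We include a
proof in the form needed here.

\begin{lemma}\label{lem:bessel}
For \(T\leq\tau\leq4T\) and \(n\in\Z\), set
\[
\nu_n(\tau)=\min\Bigl\{1,\bigl(T^{-2/3}
+T^{-1}\bigl|\tau-|n|\bigr|\bigr)^{1/2}\Bigr\}.
\]
Then
\begin{gather}
|J_n(\tau)|\lesssim(T\nu_n)^{-1/2},\qquad
|J_n'(\tau)|\lesssim(\nu_n/T)^{1/2},\label{eq:bessel}\\
|J_n(\tau)|\lesssim T^{-1/3}\exp\bigl(-T^{-1/3}(|n|-\tau)\bigr).
\label{eq:tail}
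\end{gather}
\end{lemma}

\begin{proof}
We may assume \(n\geq0\). Write \(\nu=\nu_n\), so that \(T\nu^3\geq1\). We
have \(2\pi J_n=\int_{-\pi}^\pi e^{i\vartheta}\,d\theta\) with
\(\vartheta=\tau\sin\theta-n\theta\). For \(J_n'\) there is an extra factor
\(i\sin\theta\). We use van der Corput's lemma \cite[Chapter~VIII]{Stein}.

If \(C\) is large, then \(|\vartheta'|\gtrsim T\theta^2\) for
\(C\nu\leq|\theta|\leq\pi\). After a dyadic decomposition, this region
contributes \(O((T\nu^2)^{-1})\) to \(J_n\) and \(O((T\nu)^{-1})\) to
\(J_n'\). Both are acceptable.

On \(|\theta|\leq C\nu\), the supremum and variation of \(\sin\theta\) are
\(O(\nu)\). It thus suffices to bound the integral of \(e^{i\vartheta}\)
over any subinterval by \(O((T\nu)^{-1/2})\). This is trivial if
\(\nu\leq2T^{-1/3}\). Otherwise \(|\tau-n|\geq\frac34T\nu^2\). For small
\(c\) we then have \(|\vartheta'|\gtrsim T\nu^2\) where
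\(|\sin\theta|\leq c\nu\), and \(|\vartheta''|\gtrsim T\nu\) elsewhere.
This proves \eqref{eq:bessel}.

For \eqref{eq:tail}, move the contour to \(\theta-ia\) with
\(a=T^{-1/3}\). The modulus of the integrand becomes
\[
e^{\tau\sinh a\cos\theta-na}\lesssim
e^{(\tau-n)a}e^{-\tau a(1-\cos\theta)},
\]
and the last factor has integral \(O(T^{-1/3})\).
\end{proof}

We record three consequences. For \(T/2\leq t\leq2T\),
\begin{equation}\label{eq:Kbounds}
|K(t,x)|\lesssim T^{-d/3},\qquad
|\partial_t(e^{2dit}K(t,x))|\lesssim T^{-d/3-1/6}.
\end{equation}
For \(2\leq b<4\) and \(T\leq\tau\leq4T\),
\begin{equation}\label{eq:Jsum}
\sum_n|J_n(\tau)|^b\lesssim T^{1-b/2}.
\end{equation}
Finally, \(\int_T^{4T}|J_n|^3\lesssim T^{-1/2}\). Applying H\"older's
inequality to three factors in \eqref{eq:product}, and bounding the others
by \(1\), we get
\begin{equation}\label{eq:sup}
|R_T(\lambda,x)|\lesssim T^{-1/2}.
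\end{equation}

\section{Separable estimates integrated in the energy}\label{sec:sep}

A cube of side \(\rho\) is a product of \(d\) sets of \(\rho\) consecutive
integers. Put \(\omega_T(\lambda)=T^{-1/3}+|\lambda-2d|\).

\begin{proposition}\label{prop:energy}
Let \(B\) be a cube of side \(\rho\leq T\), and put
\(\rho_*=\max\{\rho,T^{1/3}\}\). Then
\[
\sum_{x\in B}\int_\R\omega_T(\lambda)|R_T(\lambda,x)|^2\,d\lambda
\lessapprox\rho^d\rho_*^{(3-d)/2}T^{-(d+1)/2}.
\]
For a single point, the right-hand side is \(T^{-2d/3}\).
\end{proposition}

\begin{proof}
Fix \(x\), and set
\[
f=\phi(\tau/2T)\prod_jJ_{x_j},\qquad
\nu=\max_j\nu_{x_j},\qquad
g_x=\nu^{1/2}\prod_j(T\nu_{x_j})^{-1/2}.
\]
By \eqref{eq:bessel}, \(|f|\lesssim\nu^{-1/2}g_x\) and
\(|f'|\lesssim\nu^{1/2}g_x\). The function \(\nu\) is Lipschitz, and
\(|\nu'|\leq(T\nu)^{-1}\leq\nu^2\). A smooth dyadic partition in the size
of \(\nu\) therefore splits \(f\) into \(O(\log2T)\) pieces \(f_\mu\), with
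\(T^{-1/3}\lesssim\mu\lesssim1\), such that
\[
\mu|f_\mu|^2+\mu^{-1}|f_\mu'|^2\lesssim g_x^2.
\]
Since \(\omega_T\lesssim\mu+\mu^{-1}|\lambda-2d|^2\), Plancherel's theorem
and \eqref{eq:product} give
\[
\int\omega_T|R_T(\lambda,x)|^2\,d\lambda
\lessapprox\int_T^{4T}g_x^2\,d\tau
\leq T^{-d}\sum_{k=1}^d\int_T^{4T}\prod_{j\neq k}\nu_{x_j}^{-1}\,d\tau.
\]
Write \(B=\prod B_j\) and \(N_j=\sum_{n\in B_j}\nu_n^{-1}\). The definition
of \(\nu_n\) gives, on \([T,4T]\),
\[
\|N_j\|_{L^\infty}\lesssim\rho(T/\rho_*)^{1/2},\qquad
\|N_j\|_{L^2}^2\lesssim\rho^2T\log2T.
\]
Sum over \(x\in B\), and use H\"older's inequality with \(d-1\geq2\) equal
exponents. The result is
\[
\lessapprox T^{-d}\rho\max_j\|N_j\|_{L^{d-1}}^{d-1}
\lessapprox T^{1-d}\rho^d(T/\rho_*)^{(d-3)/2}.\qedhere
\]
\end{proof}

The next proposition replaces the loss \(T^\varepsilon\) by a loss that
depends only on the smoothness of the two sources.

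\begin{proposition}[Bilinear estimate]\label{prop:bilinear}
Let \(1<s\leq2\) and \(1/s+1/q=1\). Let \(I\) and \(\chi\) be as in
Proposition~\ref{prop:tele}, and let \(\Theta\in L^4(I)\) be bounded near
\(2d\). Suppose that \(\|v_1\|_s=\|v_2\|_s=1\), that \(1\leq L\leq T\), and
that \(u_1,u_2\in C^\infty(I;\ell^q)\) satisfy
\[
\|\partial_\lambda^nu_j(\lambda)\|_q\leq L^n\Theta(\lambda),
\qquad 0\leq n\leq d+1.
\]
Then, for every \(\varepsilon>0\),
\[
\left|\int e^{-it\lambda}\chi\,(v_1u_1,R_Tv_2u_2)\,d\lambda\right|
\leq C_\varepsilon L^\varepsilon T^{-d/3}(1+|t|/T)^{-d}.
\]
\end{proposition}

\begin{proof}
The weights \(\pi(z,w)=|v_1(z)v_2(w)|^s\) have sum \(1\). For a convolution
operator \(k(\lambda)\), the H\"older and Jensen inequalities give
\[
|(v_1u_1,kv_2u_2)|
\leq\Theta^2\Bigl(\sum_{z,w}\pi(z,w)|k(\lambda,z-w)|^s\Bigr)^{1/s}
\leq\Theta^2\Bigl(\sum_{z,w}\pi(z,w)|k(\lambda,z-w)|^2\Bigr)^{1/2}.
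\]
Hence, for any positive function \(\omega\),
\begin{equation}\label{eq:jensen}
\int_I|(v_1u_1,kv_2u_2)|\,d\lambda\leq
\Bigl(\int_I\frac{\Theta^4}\omega\Bigr)^{1/2}
\sup_z\Bigl(\int\omega|k(\lambda,z)|^2\,d\lambda\Bigr)^{1/2}.
\end{equation}
The same holds with \(L^{-n}\partial_\lambda^nu_j\) in place of \(u_j\).

Suppose that \(L\geq T^{1/6}\). Take \(\omega=\omega_T\), for which
\(\int_I\Theta^4/\omega\lesssim\log2T\). We apply \eqref{eq:jensen} and
Proposition~\ref{prop:energy} directly if \(|t|\leq T\), and after \(d+1\)
integrations by parts otherwise. Each derivative costs at most \(T\). Since
\(T^{\varepsilon/6}\leq L^\varepsilon\), the claim follows.

Suppose that \(L<T^{1/6}\). Choose \(\zeta\in C_c^\infty((-1,1))\) whose
integer translates sum to \(1\). Then
\(R_T=\sum_{|m|\leq3T/L}e^{imL\lambda}k_m\), where
\[
k_m(\lambda,z)=i\int e^{i\tau\lambda}\zeta(\tau/L)\,
\phi\Bigl(\frac{\tau+mL}T\Bigr)K(\tau+mL,z)\,d\tau.
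\]
By \eqref{eq:Kbounds}, we can write
\(\partial_\lambda^nk_m(\lambda,z)=\int e^{i\tau(\lambda-2d)}f(\tau)\,d\tau\)
with \(f\) supported in \([-L,L]\) and
\(|f|+L|f'|\lesssim L^nT^{-d/3}\). For
\(\omega=L^{-1}+L|\lambda-2d|^2\), it follows that
\[
\int\omega|\partial_\lambda^nk_m(\lambda,z)|^2\,d\lambda
\lesssim L^{2n}T^{-2d/3}.
\]
Also \(\int_I\Theta^4/\omega\lesssim1\), since \(\Theta\) is bounded near
\(2d\). Integration by parts and \eqref{eq:jensen} bound the contribution
of \(k_m\) by \(CT^{-d/3}(1+|t/L-m|)^{-d-1}\). Summing over
\(|m|\leq3T/L\) proves the claim.
\end{proof}

For Theorem~\ref{thm:slow} we also need a form of the Agmon--H\"ormander
estimate \cite{AH} that includes the thresholds. For dyadic \(\rho\), put
\(B_\rho=[-2\rho,2\rho)^d\cap\Z^d\).

\begin{lemma}\label{lem:AH}
Let \(d\geq4\). For any cubes \(B,B'\) of sides \(\rho,\rho'\),
\begin{equation}\label{eq:AH1}
\sup_\lambda\|\one_BR_T(\lambda)\one_{B'}\|
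\lesssim\rho^{1/2}(\rho')^{3/2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:AH2}
\int_{I_0}\|\one_{B_\rho}R_T(\lambda)\one_{B_{\rho'}}\|\,d\lambda
\lesssim(\rho\rho')^{1/2}\min\{1,\rho\rho'/T\}^{(d-1)/2}.
\end{equation}
\end{lemma}

\begin{proof}
On \(\Z\), the resolvent at \(z=2-2\cos k\), \(\operatorname{Im}k>0\), has
kernel
\begin{equation}\label{eq:1dres}
\frac{ie^{ik|n|}}{2\sin k}.
\end{equation}
After composition with the multiplier \(\sin D\), the kernel has modulus at
most \(1/2\). By Plancherel's theorem in the remaining variables,
\(\sin D_j\,R_0(z)\) maps \(\ell^1_{x_j}\ell^2\) to
\(\ell^\infty_{x_j}\ell^2\) uniformly in \(z\). Write
\(e^t\phi(t)=\int e^{it\mu}\varpi(\mu)\,d\mu\) with \(\varpi\) a Schwartz
function. Then
\(R_T(\lambda)=\int R_0(\lambda+(\mu+i)/T)\varpi(\mu)\,d\mu\), so
\(\sin D_j\,R_T\) has the same mapping property.

Off the critical points of \(h_0\), take a smooth partition
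\(1=\sum_\theta\psi_\theta\) over dyadic \(\theta\leq1\), with
\(\sum_j\sin^2\xi_j\simeq\theta^2\) on the support of \(\psi_\theta\). Then
\[
\psi_\theta=\sum_jm_{j,\theta}\sin\xi_j,\qquad
m_{j,\theta}=\frac{\psi_\theta\sin\xi_j}{\sum_k\sin^2\xi_k}.
\]
The kernel of \(m_{j,\theta}(D)\) is
\(O(\theta^{d-1}(1+\theta|x|)^{-2d})\). Its norm is \(O(\theta^{-1})\) in
\(\ell^1\) and \(O(\theta^{(d-3)/2})\) in \(\ell^1_{x_j}\ell^2\). The Young
and Cauchy--Schwarz inequalities give
\[
\|\one_BR_T\psi_\theta(D)\one_{B'}\|
\lesssim\theta^{-1}(\rho\rho')^{1/2}\min\{1,\theta\rho'\}^{(d-1)/2}.
\]
Since \(d\geq4\), summation in \(\theta\) proves \eqref{eq:AH1}.

Put \(\mu=\operatorname{dist}(\lambda,4\Z)\). The terms with
\(\theta\geq c\mu^{1/2}\) sum to \(O(\mu^{-1/2}(\rho\rho')^{1/2})\). If
\(c\) is small, then \(|h_0-\lambda|\geq\mu/2\) on the supports of the other
terms. There the symbol of \(R_T\) is \(O(T(1+T\mu)^{-2})\). Integrating in
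\(\lambda\) bounds the left side of \eqref{eq:AH2} by
\(C(\rho\rho')^{1/2}\).

Finally, assume by symmetry that \(\rho\geq\rho'\). From \eqref{eq:bessel}
and \(\sum_nJ_n^2=1\) we get
\(\sum_{|n|\leq4\rho}J_n(\tau)^2\lesssim\rho/T\). Plancherel's theorem in
time then gives the Hilbert--Schmidt bound
\[
\int\|\one_{B_\rho}R_T\one_{B_{\rho'}}\|_{\mathrm{HS}}^2\,d\lambda
\lesssim T(\rho\rho'/T)^d.
\]
The Cauchy--Schwarz inequality completes the proof of \eqref{eq:AH2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let \(\eta>0\) be small, with \(2\eta<\beta-2\), and set
\[
X=\jb x^{1/2+\eta}\ell^2,\qquad Y=\ell^1+\jb x^{-3/2-\eta}\ell^2.
\]
By \eqref{eq:sup},
\(\|\one_BR_T\one_{B'}\|\lesssim(\rho\rho')^{d/2}T^{-1/2}\). A geometric
mean with \eqref{eq:AH1} gives
\[
\|\one_BR_T\one_{B'}\|\lesssim
\rho^{(1+\eta)/2}(\rho')^{(3+\eta)/2}T^{-\eta/(2d)}.
\]
Sum this over dyadic shells, taking \(B'\) to be a point for the \(\ell^1\)
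part of \(Y\). This proves \eqref{eq:adm}. Since \(\beta>2+2\eta\), the
pair \((X,Y)\) is admissible.

Write \(a_T^x=\delta_x+\sum_\rho a_\rho\), where \(a_\rho\) is the
restriction of \(-VG_T\delta_x\) to \(\rho\leq\jb z<2\rho\). By
\eqref{eq:Gbounds},
\[
\|\partial_\lambda^na_\rho\|_2\lesssim T^n\rho^{1/2+\eta-\beta}
\]
uniformly in \(x\). Decompose \(a_{T/2}^y\) in the same way. We estimate
the \(L^1(I)\) norm of \((a_T^x,R_Ta_{T/2}^y)\), using
\(\int_I\omega_T^{-1}\lessapprox1\).

By Proposition~\ref{prop:energy}, the two point masses contribute
\(\lessapprox T^{-d/3}\leq T^{-\alpha}\).

A point mass and a shell with \(4\rho\leq T\) contribute, by the same
proposition,
\[
\lessapprox T^\eta\cdot
\rho^{(d+1)/2-\beta}\rho_*^{(3-d)/4}T^{-(d+1)/4}.
\]
The second factor is nondecreasing for \(\rho\leq T^{1/3}\), and is
monotone for \(T^{1/3}\leq\rho\leq T\). It equals \(T^{-(d-1+2\beta)/6}\)
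at \(\rho=T^{1/3}\) and \(T^{1-\beta}\) at \(\rho=T\). So it is at most
\(T^{-\alpha}\). For \(4\rho>T\) we use
\(\int\|R_T\delta_0\|_2^2\,d\lambda\lesssim T\), and these shells
contribute \(O(T^{1+\eta-\beta})\) in total.

By \eqref{eq:AH2}, the pairs of shells contribute
\[
\lesssim\sum_{\rho,\rho'}(\rho\rho')^{1+\eta-\beta}
\min\{1,\rho\rho'/T\}^{(d-1)/2}\lessapprox T^{1+\eta-\beta}.
\]

The \(L^1(I)\) norm is thus \(O(T^{-\alpha+2\eta})\), and every
\(\lambda\)-derivative costs a factor \(T\). Integration by parts gives
\eqref{eq:goal} with exponent \(\alpha-2\eta\), and
Proposition~\ref{prop:tele} applies.
\end{proof}

\section{Cosine coordinates and summability of the Green function}
\label{sec:cos}

For \(c\in(-1,1)^d\), put
\[
\kappa(c)=\sum_j\Bigl(\frac1{c_j}-c_j\Bigr),\qquad
\mathcal K(c)=\kappa(c)\prod_jc_j=\sum_j(1-c_j^2)\prod_{k\neq j}c_k.
\]
When \(c_j=\cos\xi_j\), the polynomial \(\mathcal K\) is a constant multiple
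of the bordered Hessian determinant of \(h_0\). At a regular point, it
vanishes exactly when the Gaussian curvature of the level set does.

Let \(w(c)=(1-c^2)^{-1/2}\) for \(|c|<1\), and \(w(c)=0\) otherwise. For
\(0<\gamma<1\), define
\begin{align*}
D_\gamma(E)&=\int_{c_1+\dots+c_d=E}|\mathcal K(c)|^{-\gamma}
\prod_{j=1}^dw(c_j)\,dc_1\cdots dc_{d-1},\\
\mathcal D_T(\lambda)&=1+\int_{-d}^d
\frac{D_\gamma(E)}{T^{-1}+|E+\lambda/2-d|}\,dE.
\end{align*}

\begin{proposition}\label{prop:lb}
Let \(0<\gamma<1\) and \(b=2+2\gamma\). Uniformly in \(\lambda\in\R\),
\[
\sum_x|R_T(\lambda,x)|^b\lessapprox T^{1-\gamma(d-1)}\mathcal D_T(\lambda).
\]
\end{proposition}

\begin{proof}
We may assume \(T\geq8\) and sum only over \(x_j\geq0\). Put
\(L=\tau-\max_jx_j\), and split the integral \eqref{eq:product} according
to whether \(L\leq T^{1/3}\).

\emph{The region \(L\leq T^{1/3}\).} Here \(\tau\leq x_k+T^{1/3}\) for some
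\(k\). By \eqref{eq:tail}, the function
\(\one_{\{\tau\leq n+T^{1/3}\}}|J_n(\tau)|\) has bounded integral in
\(\tau\in[T,4T]\) and bounded sum in \(n\). By Jensen's inequality and
\eqref{eq:Jsum}, the contribution of this region is
\[
\lesssim\sum_k\sum_x\int_T^{4T}\one_{\{\tau\leq x_k+T^{1/3}\}}|J_{x_k}|
\prod_{j\neq k}|J_{x_j}|^b\,d\tau\lesssim T^{1-\gamma(d-1)}.
\]

\emph{The region \(L>T^{1/3}\).} For \(\tau>n+T^{1/3}\), put
\(c=(1-n^2/\tau^2)^{1/2}\simeq\nu_n\) and \(Z=\frac12(J_n-iJ_n'/c)\). Then
\(J_n=Z+\overline Z\). Bessel's equation \(J_n''+J_n'/\tau+c^2J_n=0\) and
the identity \(c'=(1/c-c)/\tau\) give
\[
Z'=icZ+\frac{iJ_n'}{2\tau c^3}.
\]
By \eqref{eq:bessel}, \(|Z|+Tc^2|Z'-icZ|\lesssim(Tc)^{-1/2}\). The
integrand in \eqref{eq:product} is therefore a sum of \(2^d\) terms
\(e^{i\Phi}a\), one for each choice of signs in
\(c_j=\pm(1-x_j^2/\tau^2)^{1/2}\), with
\[
\Phi'=\frac\lambda2-d+\sum_jc_j,\qquad
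\Phi''=\frac{\kappa(c)}\tau,\qquad
|a|+L|a'|\lesssim A:=\prod_j(T|c_j|)^{-1/2}.
\]
We have used \(L\simeq T\min_jc_j^2\). Fix one term, and put
\(\varrho=L^{-1}+|\Phi''|^{1/2}\).

Decompose the range of \(\tau\) dyadically in \(L\). Then decompose it
according to the sign and the dyadic size of \(\Phi''\), grouping together
the sizes below \(L^{-2}\). Since \(\Phi''\) is a semialgebraic function of
\((\tau,x)\), each resulting set has \(O_d(1)\) components. We obtain
\(O(\log^2T)\) intervals \(U\). On each of them, \(L\), \(A\), and
\(\varrho\) are constant up to bounded factors, \(|U|\lesssim L\), and
\(\Phi'\) is monotone. Moreover, either \(|U|\lesssim1/\varrho\) or
\(|\Phi''|\simeq\varrho^2\). With \(m=\inf_U|\Phi'|\), van der Corput's
lemma gives
\[
\left|\int_Ue^{i\Phi}a\,d\tau\right|\lesssim A\min\{|U|,(\varrho+m)^{-1}\}.
\]
Because \(|\Phi''|\leq\varrho^2\), we have \(|\Phi'|\lesssim\varrho+m\) on
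a subinterval of length comparable to \(\min\{|U|,1/\varrho\}\). Hence
\[
\left|\int_Ue^{i\Phi}a\,d\tau\right|^b
\lesssim A^b\min\{|U|,1/\varrho\}(\varrho+m)^{1-b}
\lesssim\int_UA^b(\varrho+|\Phi'|)^{1-b}\,d\tau.
\]
Up to a power of \(\log T\), it remains to estimate
\begin{equation}\label{eq:remaining}
\int_T^{4T}\sum_{x:\,L>T^{1/3}}A^b(\varrho+|\Phi'|)^{-1-2\gamma}\,d\tau.
\end{equation}

Fix \(\tau\), and let \(x\) vary over a unit cube \(x+[0,1]^d\). Then \(L\)
and \(|c_j|\) change by bounded factors. Since
\(|\partial_{x_j}c_j|\lesssim(T|c_j|)^{-1}\), the quantities \(\Phi'\) and
\(\Phi''\) change by \(O(L^{-1})\) and \(O(L^{-2})\), respectively. So the
summand changes by a bounded factor, and we may replace the sum by an
integral over \((0,\tau)^d\). In the variables \(c_j\),
\begin{gather*}
A^b\,dx\simeq T^{-\gamma d}\prod_j|c_j|^{-\gamma}w(c_j)\,dc,\\
(\varrho+|\Phi'|)^{-1-2\gamma}\lesssim
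T^\gamma|\kappa(c)|^{-\gamma}(T^{-1}+|\Phi'|)^{-1}.
\end{gather*}
Thus \eqref{eq:remaining} is
\(O(T^{1-\gamma(d-1)}\mathcal D_T(\lambda))\).
\end{proof}

\begin{lemma}[Negative powers of the curvature]\label{lem:curv}
If \(d\geq4\) and \(0<\gamma<1/3\), then \(D_\gamma\) is bounded. If
\(d=3\) and \(0<\gamma<1\), then \(D_\gamma\) is integrable, and it is
bounded on \([-1/4,1/4]\).
\end{lemma}

\begin{proof}
Let \(d\geq4\). For \(\theta\in\R\), put
\(f_\theta(c)=e^{i\theta(1/c-c)}|c|^{-\gamma}w(c)\). This function belongs
to \(L^1\cap L^{4/3}(\R)\). Since \(f_\theta(-c)=\overline{f_\theta(c)}\),
its Fourier transform is real. Consequently its convolution powers satisfy
\[
|f_\theta^{*d}(E)|\leq\frac{\|f_0\|_1^{d-4}}{2\pi}
\int(\widehat{f_\theta})^4=\|f_0\|_1^{d-4}f_\theta^{*4}(0).
\]
Here \(f_\theta^{*d}(E)\) is the integral of
\(e^{i\theta\kappa(c)}\prod_jf_0(c_j)\) over the hyperplane
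\(\sum c_j=E\). Averaging in \(\theta\) against a Gaussian replaces
\(e^{i\theta\kappa}\) by \(e^{-a\kappa^2}\) on both sides. Integrating
against \(a^{\gamma/2-1}\,da\) over \(a>0\) then replaces it by a constant
times \(|\kappa|^{-\gamma}\). So \(D_\gamma(E)\) is at most a constant
times its value for \(d=4\) and \(E=0\).

On the hyperplane \(c_1+c_2+c_3+c_4=0\),
\[
\mathcal K(c)=-(c_1+c_2)(c_1+c_3)(c_2+c_3).
\]
The three linear forms are independent. Hence \(|\mathcal K|^{-\gamma}\) is
locally in \(L^r\) for some \(r>3\). The conjugate exponent satisfies
\(r'<3/2\), so \(w^{r'}\in L^{4/3}\). By Young's inequality,
\(\prod_{j=1}^4w(c_j)\) lies in \(L^{r'}\) of the hyperplane. H\"older's
inequality proves the first assertion.

Let \(d=3\). Under the map \(y=1/c-c\), the finite measure \(f_0\,dc\) has
an image with density \(P(y)\leq c^2f_0(c)\leq|y|^{-1/2}\). Thus
\(P\in L^1\cap L^{3/2}\) and \(P^{*3}\in L^1\cap L^\infty\). It follows
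that
\[
\int D_\gamma(E)\,dE=\int|y|^{-\gamma}P^{*3}(y)\,dy<\infty.
\]
Now let \(|E|\leq1/4\). On the plane \(c_1+c_2+c_3=E\),
\[
\mathcal K(c)=\tfrac12(E^2-|c|^2)-Ec_1c_2c_3.
\]
If \(\max|c_j|\geq1/2\), then
\(-\mathcal K\geq\frac38|c|^2-\frac1{32}\geq\frac1{16}\). This region
contributes \(O(w^{*3}(E))=O(1)\), since \(w\in L^{3/2}\).

On the convex polygon \(\max|c_j|\leq1/2\), the weights are bounded and the
Hessian of \(\mathcal K\) is at most \(-\frac12\) times the identity. In
polar coordinates about a maximum point of \(\mathcal K\) on the polygon,
we have \(-\partial_r\mathcal K\geq r/2\). The set
\(\{|\mathcal K|\leq\eta\}\) therefore has area \(O(\eta)\), uniformly in
\(E\). Since \(\gamma<1\), this region also contributes \(O(1)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We may assume \(s>1\). Its conjugate exponent satisfies
\(2d/(d-1)<q<\infty\). We first find an admissible pair and a function
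\(\Theta\geq1\) in \(L^4(I_0)\), bounded near \(2d\), such that
\begin{equation}\label{eq:lq}
\|\partial_\lambda^n(G_T-G_{T/2})\delta_x\|_q
\lesssim T^{n-\varepsilon_0}\Theta(\lambda)
\end{equation}
uniformly in \(x\). The number \(\varepsilon_0>0\) may decrease along the
way.

\emph{The case \(d\geq4\).} Let \(\gamma<1/(d-1)\) and \(b=2+2\gamma\). By
Proposition~\ref{prop:lb}, Lemma~\ref{lem:curv}, and \eqref{eq:sup},
\[
\|R_T(\lambda)\delta_0\|_q^q\lessapprox T^{1-\gamma(d-1)-(q-b)/2}.
\]
The exponent is negative when \(\gamma\) is close to \(1/(d-1)\). So
\((\ell^q,\ell^1)\) is admissible, and \eqref{eq:Gbounds} gives
\eqref{eq:lq} with \(\Theta=1\).

\emph{The case \(d=3\).} The squared modulus of the symbol of \(R_T\) is at
most \(CT\operatorname{Im}(h_0-\lambda-i/T)^{-1}\). Hence \eqref{eq:taira}
implies
\begin{equation}\label{eq:ST}
\|R_T(\lambda)\|_{\ell^{6/5}\to\ell^2}\lesssim T^{1/2}.
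\end{equation}
Interpolate with \eqref{eq:sup}, giving weight \(3/(2q)<1/2\) to
\eqref{eq:ST}. This proves \eqref{eq:adm} for
\[
X=\ell^{4q/3},\qquad Y=\ell^p,\qquad
\frac1p=1-\frac1{4q}=\frac1s+\frac3{4q}.
\]
By H\"older's inequality, this pair is admissible.

To pass from \(X\) to \(\ell^q\), choose \(\gamma\in(0,1)\) with
\(\gamma>4-q\). Proposition~\ref{prop:lb} and \eqref{eq:sup} give
\(T\|R_T\delta_0\|_{2q-2}^{2q-2}\lessapprox T^{4-q-\gamma}\mathcal D_T\).
Thus this quantity is \(O(T^{-2\varepsilon_1}\mathcal D_T)\) for some
\(\varepsilon_1>0\). Define
\[
\Theta(\lambda)^4=\sum_{T\geq1}T^{-\varepsilon_1}\mathcal D_T(\lambda).
\]
By Lemma~\ref{lem:curv}, \(\mathcal D_T\) is \(O(\log2T)\) both in
\(L^1(I_0)\) and pointwise for \(|\lambda-6|\leq1/4\). So \(\Theta\) has the
required properties. Interpolate the \(\ell^1\to\ell^{2q-2}\) bound with
\eqref{eq:ST}, giving the latter weight \(1/q\). With
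\(1/p_1=1-1/(6q)\), we obtain
\[
\|R_Tf\|_q\lesssim(T^{-2\varepsilon_1}\mathcal D_T)^{1/(2q)}\|f\|_{p_1}
\lesssim T^{-\varepsilon_0}\Theta^{2/3}\|f\|_1^{1/3}\|f\|_Y^{2/3}.
\]

For \(\lambda\in I\) with \(\Theta(\lambda)<\infty\), introduce the norms
\[
\|u\|_{X_\lambda}=\|u\|_X+\Theta(\lambda)^{-1}\|u\|_q,\qquad
\|f\|_{Y_\lambda}=\|f\|_Y+\Theta(\lambda)^{-1}\|f\|_1.
\]
Uniformly in \(\lambda\), the potential maps \(X_\lambda\) to
\(Y_\lambda\), and
\[
\|R_Tf\|_{X_\lambda}\lesssim
T^{-\varepsilon_0}\|f\|_{Y_\lambda}^{1/3}\|f\|_Y^{2/3}.
\]
By summation, \(T^{-n}\partial_\lambda^nS_T\) obeys the same bound without
the factor \(T^{-\varepsilon_0}\).

Let \(f\in\ell^1\) and \(u=G_Tf\). Then \(u=S_T(f-Vu)\in\ell^2\), so
\(\|u\|_{X_\lambda}\) is finite. Also \(\|f-Vu\|_Y\lesssim\|f\|_Y\) by
\eqref{eq:Gbounds}. Therefore
\[
\|u\|_{X_\lambda}\lesssim
\bigl(\|f\|_{Y_\lambda}+\|u\|_{X_\lambda}\bigr)^{1/3}\|f\|_Y^{2/3},
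\]
which implies \(\|G_T\|_{Y_\lambda\to X_\lambda}\lesssim1\). The identities
\eqref{eq:identities} now give \eqref{eq:Gbounds} with
\((X_\lambda,Y_\lambda)\) in place of \((X,Y)\). Since
\(\|\delta_x\|_{Y_\lambda}\leq2\), this proves \eqref{eq:lq}.

\emph{Conclusion.} Put \(v_x=\delta_x+|V|\), so that
\(1\leq\|v_x\|_s\leq1+\|V\|_s\). Summing over dyadic \(L\), write
\[
a_T^x=v_x\sum_{T_0\leq L\leq T}u_L^x,\qquad
u_{T_0}^x=\frac{a_{T_0}^x}{v_x},\qquad
u_L^x=-\frac V{v_x}(G_L-G_{L/2})\delta_x\quad(L>T_0),
\]
with \(0/0=0\). By \eqref{eq:lq} and the smoothness of \(G_{T_0}\) on
\(\ell^2\), we have
\(\|\partial_\lambda^nu_L^x\|_q\lesssim L^{n-\varepsilon_0}\Theta\). Apply
Proposition~\ref{prop:bilinear} to each pair \(u_L^x,u_{L'}^y\), with scale
\(\max\{L,L'\}\) and \(\varepsilon=\varepsilon_0/2\). Since
\[
\sum_{L,L'}(LL')^{-\varepsilon_0}\max\{L,L'\}^{\varepsilon_0/2}<\infty,
\]
we obtain \eqref{eq:goal} with \(\alpha=d/3\).
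Proposition~\ref{prop:tele} gives the theorem.
\end{proof}

\section{Necessary conditions and sharpness}\label{sec:sharp}

As in the Euclidean example of Goldberg and Visan \cite{GV}, the potential
will oscillate in step with the first Born term. The incoming wave is a
Knapp packet, as in \cite{SK,Chen}, centered at the frequency
\(\xi^0=(\pi/2,\dots,\pi/2)\). Write \(e_\xi(x)=e^{ix\cdot\xi}\) and
\(x=(x',x_d)\).

\subsection{A focusing potential}
Let \(\eta^0\in(0,\pi)^d\) have cosines \((1,\dots,1,1-d)/d\). It lies on
\(M=\{h_0=2d\}\). At this point \(\kappa=d(d-1)-d/(d-1)\neq0\), so the
Gaussian curvature of \(M\) does not vanish. The reflection
\(\eta\mapsto2\xi^0-\eta\) preserves \(M\cap(0,\pi)^d\). Choose a nonzero,
reflection-invariant measure \(\mu\geq0\) on \(M\) with smooth density,
supported close to \(\eta^0\) and its reflection. Then
\[
F(x)=\int e^{i(\eta-\xi^0)\cdot x}\,d\mu(\eta)
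\]
is real. By stationary phase, \(|F(x)|\lesssim\jb x^{-(d-1)/2}\). The
normals to \(M\) on \(\operatorname{supp}\mu\) have nonzero last component,
so \(F\) decays rapidly in the region \(|x|\geq C|x_d|\) for large \(C\).

Define
\[
W_T(x)=T^{-1}F(x)\one_{\{-2T\leq x_d<-T\}}.
\]
These functions have disjoint supports for distinct dyadic \(T\). For every
\(N\),
\begin{equation}\label{eq:W}
|W_T(x)|\leq C_NT^{-(d+1)/2}(T/|x|)^N\one_{\{|x|\geq T\}}.
\end{equation}

\begin{lemma}\label{lem:focus}
There are \(c_0,c_1>0\) such that, for \(|\xi-\xi^0|\leq c_1/T\), the
function \(u=R_0^+(h_0(\xi))(W_Te_\xi)\) satisfies
\[
\operatorname{Im}u(0)\geq2c_0,\qquad \|\jb x^{-1}u\|_2\leq C,
\]
with constants independent of \(T\) and \(\xi\).
\end{lemma}

\begin{proof}
Put \(\zeta=\xi-\xi^0\). For \(\eta\in\operatorname{supp}\mu\) and small
\(\zeta\), define \(k\in(0,\pi)\) by \(h_0(\eta'+\zeta',k)=h_0(\xi)\). Then
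\(k=\eta_d+O(|\zeta|)\) and \(\sin k\gtrsim1\). The Fourier transform in
\(x'\) and \eqref{eq:1dres} give
\[
u(x)=\int e^{i(\eta'+\zeta')\cdot x'}\frac i{2T\sin k}
\sum_{-2T\leq n<-T}e^{ik|x_d-n|+i(\eta_d+\zeta_d)n}\,d\mu(\eta).
\]
At \(x=0\), each of the \(T\) terms in the sum equals \(1+O(T|\zeta|)\).
Hence
\[
u(0)=i\int\frac{d\mu(\eta)}{2\sin\eta_d}+O(c_1),
\]
which proves the first claim for small \(c_1\).

The map \(\eta\mapsto\eta'\) is injective on \(\operatorname{supp}\mu\),
and \(\mu\) has bounded density in these coordinates. By Plancherel's
theorem, \(\|u(\cdot,x_d)\|_2\leq C\) for every \(x_d\). The second claim
follows by summing in \(x_d\).
\end{proof}

\subsection{Superposition of scales}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We may take \(\varepsilon\) small and ignore fixed multiples of it in the
bounds on \(V\). Put \(\sigma=(d+1)/2-\beta\), \(T_1=2\), and
\(T_{k+1}=T_k^{d+4}\). Let \(\varepsilon_k=\varepsilon\) if \(\sigma>0\),
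and \(\varepsilon_k=\varepsilon/k\) if \(\sigma=0\). Define
\[
V=\sum_{k\geq1}\varepsilon_kT_k^\sigma W_{T_k},\qquad
V_n=\sum_{k\leq n}\varepsilon_kT_k^\sigma W_{T_k},\qquad
A_n=\sum_{k\leq n}\varepsilon_kT_k^\sigma.
\]
By \eqref{eq:W}, \(|V_n|\leq|V|\lesssim\varepsilon\jb x^{-\beta}\). If
\(\sigma=0\) and \(s=2d/(d+1)\), then
\(\|V\|_s^s\lesssim\sum\varepsilon_k^s\lesssim\varepsilon^s\).

By \eqref{eq:tt}, the operators \(R_0(z)V\) and \(R_0(z)V_n\) have norm
\(O(\varepsilon)\) on \(\jb x\ell^2\). For small \(\varepsilon\), the
potential \(V\) is nonresonant and \(\jb x^{-1}(H-z)^{-1}\jb x^{-1}\) is
uniformly bounded. In particular, the spectrum of \(H\) is purely
absolutely continuous.

Let \(H_n=H_0+V_n\) for \(n\geq1\). The function \(V_n\) decays rapidly, and
the kernel of \(R_0(z)\) is bounded and converges pointwise as \(z\)
approaches the real axis from above. We may therefore take boundary values
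term by term in the Neumann series. For \(|\xi-\xi^0|\leq c_1/T_n\),
Lemma~\ref{lem:focus} applies to each \(W_{T_k}\) with \(k\leq n\), and
gives
\begin{equation}\label{eq:amplify}
\operatorname{Im}\bigl[(H_n-h_0(\xi)-i0)^{-1}V_ne_\xi\bigr](0)
\geq(2c_0-C\varepsilon)A_n\geq c_0A_n.
\end{equation}

Fix a smooth \(g\geq0\) with \(\int g=1\), supported in
\(|\zeta|\leq\min\{c_1,1/2\}\). Set \(T=T_n\), \(t=T^3\), and
\[
\psi=\int g(T(\xi-\xi^0))e_\xi\,d\xi,\qquad f=e^{itH_0}\psi.
\]
All constants below are independent of \(n\). We have
\(h_0(\xi^0+\zeta)=2d+2\sum_j\sin\zeta_j\), and the functions
\(T^3(\sin(\zeta_j/T)-\zeta_j/T)\) are bounded in \(C^\infty\) on
\(\operatorname{supp}g\). It follows that
\[
|f(x)|\lesssim T^{-d}\bigl(1+T^{-1}|x+2t(1,\dots,1)|\bigr)^{-d-1},
\qquad\|f\|_1\lesssim1.
\]

Let \(\tau\geq t\). For \(|x|\leq\tau\), integration by parts in \(\xi_1\)
gives \(|e^{i\tau H_0}\psi(x)|\leq C_N(T/\tau)^N\). For \(|x|>\tau\),
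\eqref{eq:W} gives \(|V_n(x)|\leq C_N(T/\tau)^N\). Since
\(T\leq\tau^{1/3}\), we conclude that
\(\|V_ne^{i\tau H_0}\psi\|_2\leq C_N\tau^{-N}\) for every \(N\). By
Duhamel's formula,
\[
e^{-itH_n}f=\psi-i\int_0^\infty e^{-i\tau H_n}V_ne^{i\tau H_0}\psi\,d\tau
+O_{\ell^2}(T^{-d-1}).
\]
Insert a factor \(e^{-a\tau}\), integrate in \(\tau\) first, and let
\(a\downarrow0\). This gives
\[
(e^{-itH_n}f)(0)=\int g(T(\xi-\xi^0))
\Bigl(1-\bigl[(H_n-h_0(\xi)-i0)^{-1}V_ne_\xi\bigr](0)\Bigr)\,d\xi
+O(T^{-d-1}).
\]
Moreover,
\[
\|e^{-itH}-e^{-itH_n}\|\leq t\|V-V_n\|_\infty
\lesssim T^3T_{n+1}^{-2}\leq T^{-d-1}.
\]
Taking imaginary parts and using \eqref{eq:amplify}, we find that
\(|(e^{-itH}f)(0)|\geq c_0A_nT^{-d}-CT^{-d-1}\). Hence, for large \(n\),
\[
\|e^{-itH}\|_{\ell^1\to\ell^\infty}\gtrsim A_nt^{-d/3},\qquad t=T_n^3.
\]
If \(\sigma>0\), then \(A_n\geq\varepsilon t^{\sigma/3}\) and
\((d-\sigma)/3=(d-1+2\beta)/6\). If \(\sigma=0\), then \(A_n\to\infty\).
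This proves both assertions.
\end{proof}

\end{document}
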